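# Optimal pooling of sample covariance matrices for discriminant analysis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider classification into $K$ Gaussian classes with unknown means and unknown, unequal covariance matrices, when the sample sizes are proportional to the dimension. The classes differ at the critical scale, where the best error lies between zero and chance. No sparsity or spiked structure is assumed. We find the exact limiting minimax misclassification probability for every ratio of sample size to dimension. The lower bound applies to all classifiers, and one polynomial-time classifier attains it without knowing the model parameters. The optimal use of the covariance differences combines linear pooling of the class sample covariance matrices with nonlinear shrinkage of their average. For isotropic differences, the cost of the unknown common covariance matrix is determined by one explicit efficiency factor. A version based on spatial signs is minimax over centered elliptical distributions, without moment conditions.

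**Index Terms:** discriminant analysis, elliptical distribution, high-dimensional, minimax, multiclass, pooling, shrinkage, spatial sign covariance matrix.

## I. Introduction

Quadratic discriminant analysis needs one covariance matrix per class, and it breaks down when the dimension $p$ is comparable to the sample sizes. The usual remedy is to let the classes share information. Regularized discriminant analysis [2] mixes each class sample covariance matrix (SCM) with the pooled SCM and a multiple of the identity. Greene and Rayens [3] derived partial pooling from a hierarchical model. Raninen, Tyler and Ollila [1] allow general linear combinations of the class SCMs and choose the weights to minimize the mean squared error. Behind these methods lies a basic question: how small can the misclassification probability be made, and which way of pooling achieves this?

Consider independent samples of sizes $n_k$ from $\mathcal N_p(\mu_k,\Sigma_k)$, $k=1,\dots,K$, with sample means $\bar x_k$ and unbiased SCMs $S_k$. Put $\nu_k=n_k-1$, $\nu=\sum_k\nu_k$ and $S=\sum_k\nu_kS_k/\nu$. A classifier $\varphi$ uses these samples to label a new observation $x$. Its error at $\theta=(\mu_k,\Sigma_k)_{k\le K}$ is
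$$\operatorname{err}(\varphi,\theta)=\frac1K\sum_k\Pr(\varphi\ne k\mid x\text{ is from class }k).$$

For a common covariance matrix, the limiting error of ridge-regularized rules is given in [4], [5], and Lolas [6] optimized over spectral shrinkage functions. For unequal covariance matrices, Elkhalil et al. [7] computed the limiting errors of regularized linear and quadratic rules. Modified quadratic rules are studied in [8], [9]. These works evaluate or tune particular families of classifiers. Minimax rates are known under sparsity [10]. We know of no sharp bound over all classifiers for dense differences around a general unknown covariance matrix.

This paper makes the following contributions.

- We give the limiting minimax error in closed form for every value of $n_k/p$, including $p>\sum_kn_k$ (Theorem 1).
- We construct one data-driven classifier that attains this error at every limiting configuration of the classes.
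- We identify the optimal pooling rule and the cost of not knowing the common covariance matrix (Proposition 1).
- We solve the corresponding problem for centered elliptical populations with unknown generators, using spatial sign covariance matrices (Theorem 2).

The main difficulty is the lower bound, because the posterior of the common eigenvectors has order $p^2$ dimensions and is not log-concave. We show that it is nearly invariant under rotations within suitable spectral blocks of $S$. We then treat the new observation as a random direction in its own sample, and apply a second-moment argument of the kind used by Diaconis and Freedman [13]. Polynomial approximation of posterior means for matrices appears in [14].

Section II states the main result and Section III describes the classifier. Section IV treats elliptical distributions and Section V concludes. Proofs are in the appendices.

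*Notation:* $\|\cdot\|$ is the Euclidean or spectral norm, $\|\cdot\|_F$ is the Frobenius norm, and $\tau(X)=\operatorname{tr}(X)/p$. For a $K\times K$ matrix-valued function $B$, the matrix $B(\Sigma)$ has blocks $B_{kl}(\Sigma)$. Limits are taken as $p\to\infty$ with $K$ fixed. The letter $L$ denotes constants that depend only on the model and may change from line to line.

## II. The optimal misclassification probability

### A. Model

Let $n_k/p\to c_k\in(0,\infty)$, and put $c=\sum_kc_k$, $\pi=(c_k/c)_k$ and $N=\operatorname{diag}(c_k)$. Write
$$\mu_k=\mu+\Sigma^{1/2}d_k,\qquad \Sigma_k=\Sigma^{1/2}(I+\Delta_k)\Sigma^{1/2}.$$

**Definition 1.** A parameter sequence has *profile* $\Pi=(H,V,\rho,C)$ if the following conditions hold. The eigenvalues of $\Sigma$ lie in a fixed compact subset of $(0,\infty)$ and their empirical law tends to $H$. Also $\|\Delta_k\|\to0$, and for all continuous $f,g$,
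$$
\begin{aligned}
d_k^\top f(\Sigma)d_l&\to\int fV_{kl}\,dH,\\
p^{-1/2}\operatorname{tr}\big(f(\Sigma)\Delta_k\big)&\to\int f\rho_k\,dH,\\
p^{-1/2}\operatorname{tr}\big(f(\Sigma)\Delta_kg(\Sigma)\Delta_l\big)&\to\iint f(s)g(t)C_{kl}(s,t)\,dH(s)\,dH(t).
\end{aligned}\tag{1}
$$
Here $V,\rho,C$ are bounded measurable functions. The matrices $V(s)$ and $C(s,t)=C(t,s)$ are symmetric positive semidefinite, and $V\pi=C\pi=0$.

The last condition is a normalization. It holds when $\mu=\sum_k\pi_k\mu_k$ and $\Sigma=\sum_k\pi_k\Sigma_k$. The kernel $C$ is the matrix of inner products used in [1], centered and resolved along the spectrum of $\Sigma$.

Thus $\|d_k\|=O(1)$, $\operatorname{tr}\Delta_k=O(\sqrt p)$ and $\|\Delta_k\|_F^2=O(\sqrt p)$. The last scale also arises in kernel clustering [11]. Theorem 1 shows that each of the three contributes at constant order to the optimal error.

### B. Main result

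Let $(\lambda_i,u_i)$ and $(s_j,w_j)$ be the eigenpairs of $S$ and $\Sigma$. Ledoit and Péché [12] proved that, when $\Delta_k=0$, the measure with masses $(u_i^\top w_j)^2/p$ at $(\lambda_i,s_j)$ converges to a nonrandom law. Its marginals are the limiting sample spectrum $F$ and $H$. The limit is unchanged when $\|\Delta_k\|\to0$.

Under this law, let $\hat f(\lambda)$ be the conditional expectation of $f(s)$ given $\lambda$. For a kernel, apply this operation in each variable. Let $\delta$ be the transform of $f(s)=s$, which is the Ledoit–Péché shrinkage function, and put $\omega(\lambda)=\lambda/\delta(\lambda)$. For $c\neq1$ and $\lambda>0$, [12] gives
$$\hat f(\lambda)=\int\frac{c^{-1}\lambda s\,f(s)}{|s\,a(\lambda)-\lambda|^2}\,dH(s),\qquad \omega(\lambda)=|a(\lambda)|^2,$$
where $a(\lambda)=1-c^{-1}-c^{-1}\lambda\breve m(\lambda)$ and $\breve m$ is the boundary value of the Stieltjes transform of $F$.

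With $B(s)=s(V(s)+N^{-1})$, define the $K\times K$ matrix
$$
\begin{aligned}
G={}&\int\lambda\,\hat V\hat B^{-1}\hat V\,dF+\frac12\int\omega\,\hat\rho\hat\rho^\top dF\\
&+\frac12\iint\omega(\lambda)\omega(\lambda')\,\hat C(\lambda,\lambda')N\hat C(\lambda,\lambda')\,dF(\lambda)\,dF(\lambda').
\end{aligned}\tag{2}
$$
We call these the mean, radial and shape terms. Finally, let
$$R(G)=1-\frac1K\,\mathbb E\max_k e^{\xi_k-G_{kk}/2},\qquad\xi\sim\mathcal N_K(0,G).$$
This is the Bayes error for $K$ normal laws with identity covariance whose means have Gram matrix $G$. For $K=2$ it equals $\Phi(-d/2)$, where $d^2=G_{11}-2G_{12}+G_{22}$ and $\Phi$ is the standard normal distribution function.

**Theorem 1.** (*Exact minimax error*) Fix a profile $\Pi$.

(i) For every sequence $\theta_p$ with profile $\Pi$, the classifier $\hat\varphi$ of Algorithm 1 satisfies
$$\limsup\operatorname{err}(\hat\varphi,\theta_p)\le R(G).$$

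(ii) For every sequence of classifiers $\varphi_p$, possibly randomized and depending on $\Pi$, there is a sequence $\theta_p$ with profile $\Pi$ and $\mu=0$ such that
$$\liminf\operatorname{err}(\varphi_p,\theta_p)\ge R(G).$$

*Proof.* See Appendices C and E. ∎

### C. Isotropic differences

Let $\gamma=\int s^2dH/(\int s\,dH)^2$ be the limiting sphericity.

**Proposition 1.** (*The efficiency factor*) If $V,\rho,C$ are constant, then
$$G=e\Big(V(V+N^{-1})^{-1}V+\tfrac12\rho\rho^\top\Big)+\tfrac12e^2\,CNC,\qquad e=\int\omega\,dF,$$
and $\max(1/\gamma,\,1-1/c)\le e\le1$.

*Proof.* See Appendix C. ∎

For example, take two equally large classes with equal means, $\rho=0$, $\Delta_1=-\Delta_2$ and $\|\Delta_1\|_F^2\sim\vartheta\sqrt p$. For isotropic differences, the minimax error is $\Phi(-\vartheta e\sqrt{c/2})$. With known parameters and $\vartheta>0$ the error would tend to zero, so this entire error comes from estimation.

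The proof identifies the optimal score for the shape term. With $\hat\Sigma=\delta(S)$, understood as a limit of polynomials in $S$, it is
$$\frac1{2\sqrt p}(x-\mu)^\top\hat\Sigma^{-1}\Big(\sum_lc_lC_{kl}S_l\Big)\hat\Sigma^{-1}(x-\mu).$$
This is the first-order term of the quadratic discriminant based on the linear pool $\hat\Sigma+p^{-1/2}\sum_lc_lC_{kl}S_l$. So the classes should be pooled linearly, and the shrinkage target should be the Ledoit–Péché estimator.

Using $q(S)$ in place of $\hat\Sigma^{-1}$ replaces $e$ in the shape term by
$$e(q)=\Big(\int\lambda q\,dF\Big)^2\Big/\int\lambda\delta q^2\,dF.\tag{3}$$
The choice $q=1$ gives $1/\gamma$. For $c>1$, the choice $q=1/\lambda$ gives $1-1/c$. The inverse of a combination of $S$ and $I$ attains $e$ only if $\delta$ is affine $F$-almost everywhere on $(0,\infty)$.

## III. The classifier

Let $\bar x_0$ be the overall sample mean and $z=x-\bar x_0$. The feature vector $\psi(x)$ of degree $D$ consists of
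$$p^{-1/2}z^\top z,\qquad p^{-1/2}z^\top S^aS_lS^bz,\qquad z^\top S^a(\bar x_l-\bar x_0),\tag{4}$$
for $0\le a,b\le D$ and $1\le l\le K$.

**Algorithm 1: Pooled discriminant analysis**

1. From each class, set aside two groups of $\lceil\sqrt p\rceil$ observations. Compute the matrices and means in (4) from the rest.
2. For each $D$ and $1/t$ in $\{1,\dots,\lceil\log p\rceil\}$, evaluate $\psi$ on the first group. Let $\bar\psi_k$ be the class means and $\hat\Gamma$ the within-class covariance matrix. Form the rule
$$\arg\min_k\ (\psi(x)-\bar\psi_k)^\top(\hat\Gamma+tI)^{-1}(\psi(x)-\bar\psi_k).$$
3. Output the rule with the fewest errors on the second group.

There are $O(\log^2p)$ features, so the running time is polynomial. No part of the profile is supplied to the algorithm.

## IV. Extension to elliptical distributions

Suppose now that class $k$ has the representation $x=r_k\Sigma_k^{1/2}u$, where $u$ is uniform on the sphere and $r_k>0$ is independent of $u$. The law of $r_k$ is unknown, may depend on $k$ and $p$, and need have no moments. The scatter matrices have a profile with $V=0$.

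Replace every observation by its spatial sign $\sqrt p\,x/\|x\|$. In Algorithm 1, omit the centering and the linear features. Then $S_k$ becomes $p$ times the spatial sign covariance matrix of class $k$. Let $G_{\rm ell}$ be (2) with $\rho$ replaced by
$$\rho-\rho^*,\qquad \rho^*=\int\omega\hat\rho\,dF\Big/\int\omega\,dF.$$

**Theorem 2.** (*Elliptical populations*) For all radial laws, the sign-based classifier has limiting error at most $R(G_{\rm ell})$. For every sequence of classifiers, there are elliptical populations with the given profile for which the limit inferior of the error is at least $R(G_{\rm ell})$.

*Proof.* See Appendix F. ∎

Thus unknown generators cost one overall scale per class. The shape term is unaffected.

## V. Conclusions

We found the exact minimax error of discriminant analysis with unknown, unequal covariance matrices in the proportional regime, together with a classifier that attains it. The results assume fixed $K$ and $\|\Delta_k\|\to0$, so covariance differences with spikes of fixed size are not covered. The elliptical result assumes a known common center. The results are asymptotic, and we give neither rates of convergence nor a numerical study.

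## Appendix A. Limits of traces and features

The features (4) are translation invariant, so we take $\mu=0$.

**Lemma 1.** Let $W$ be a product of a fixed number of factors, each an $S_k$, a $\Sigma_k$ or a continuous function of $\Sigma$. Then
$$p^{-1/2}\operatorname{tr}W=\sqrt p\,t_p+t'+o_P(1).$$
The sequence $t_p$ converges. It is determined by $W$, the eigenvalues of $\Sigma$ and the sample sizes, and it is unchanged when a factor $\Sigma_k$ is replaced by $\Sigma$. The number $t'$ is a linear combination of the limits in (1), with coefficients depending only on $W,H$ and the $c_k$.

If $u,v$ are among the $\mu_k$ and $\bar x_k$, then $u^\top Wv$ converges in probability. Its limit is an affine combination of the limits in (1), with coefficients of the same kind.

*Proof.* Write $S_k=\nu_k^{-1}\Sigma_k^{1/2}Z_kZ_k^\top\Sigma_k^{1/2}$ with standard Gaussian $Z_k$. By Wick's formula, up to $O(1/p)$, $\mathbb E\tau(W)$ is a fixed polynomial in the $p/\nu_k$ and in normalized traces of products of $\Sigma_k$'s and functions of $\Sigma$.

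Expand these products in the $\Delta_k$. Terms with one or two such factors are given by (1). Terms with three or more have trace at most $L\max_k\|\Delta_k\|\max_k\|\Delta_k\|_F^2=o(\sqrt p)$. The Gaussian Poincaré inequality gives $\operatorname{var}(\operatorname{tr}W)=O(1)$.

For $u^\top Wv$, condition on the sample means, which are independent of the $S_k$. The same two tools reduce it, up to $o_P(1)$, to a combination of forms $u^\top f(\Sigma)v$. These converge by (1) and the law of large numbers. ∎

Given the training data, the features are linear and quadratic forms in a Gaussian vector, and the quadratic forms have matrices of norm $O(p^{-1/2})$. By Lemma 1 and the central limit theorem, under class $k$,
$$\psi(x)-\psi_p^0\ \Longrightarrow\ \mathcal N(m_k,\Gamma),\tag{5}$$
conditionally on the training data, in probability, and with bounded conditional moments. The centering $\psi_p^0$ is deterministic and does not depend on $k$. The limits $m_k,\Gamma$ depend only on $\Pi$ and the $c_k$. For fixed $H$, they are continuous under bounded convergence in measure of $V,\rho,C$.

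The same statements hold for the *uncentered features*, obtained by putting $\bar x_0=0$ in (4). Centering $x$ changes each feature only by a class-independent constant plus $o_P(1)$.

## Appendix B. A least favorable prior

Call a profile *smooth* if $V,\rho$ are continuous and $C(s,t)=\sum_jC^{(j)}f_j(s)g_j(t)$ is a finite sum with continuous $f_j,g_j$ and $C^{(j)}\pi=0$. Averaging over a fine continuous partition of unity shows that every profile is a bounded limit in measure of smooth profiles with the same $H$. The matrix $G$ is continuous under such limits, because $f\mapsto\hat f$ is a conditional expectation.

Fix a smooth profile, and put
$$C_{kl}\circ X=\sum_jC^{(j)}_{kl}f_j(\Sigma)Xg_j(\Sigma),\qquad r_k(s)=\rho_k(s)-\int C_{kk}(s,t)\,dH(t),\qquad\varepsilon=p^{-1/5}.$$
The prior is a hierarchical one, in the spirit of [3].

1. Let $\Sigma=O\operatorname{diag}(s_i)O^\top$ with $O$ Haar orthogonal. The $s_i$ are fixed points in the support of $H$ whose empirical law tends to $H$.
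2. Let $I+\Delta_k=(I-E_k)^{-1}$ with $E_k$ symmetric. In the eigenbasis of $\Sigma$, let $\mathfrak g$ be the Gaussian law under which the vectors $((E_k)_{ij})_k$, $i\le j$, are independent, with mean $1_{i=j}\,p^{-1/2}r(s_i)$ and covariance $(1+1_{i=j})p^{-3/2}C(s_i,s_j)$. Draw $E$ from the law proportional to
$$1\{\max_k\|E_k\|\le\varepsilon\}\prod_k\det(I-E_k)^{-\nu_k/2}e^{-\nu_k\operatorname{tr}E_k/2}\ \mathfrak g(dE).$$
3. Put $B_p(s)=s\big(V(s)+(1+2\varepsilon)\operatorname{diag}(p/n_k)\big)$. Draw the stacked means from the centered normal law with covariance $B_p(\Sigma)/p-\operatorname{diag}(\Sigma_k/n_k)$, which is positive semidefinite.

Given $\Sigma$, the stacked sample means $\bar x$ then have law $\mathcal N(0,B_p(\Sigma)/p)$ and are independent of $E$ and the $S_k$.

Let $\mathbb P_k$ be the joint law of $\Sigma$, the training data and $x$, when $x$ comes from class $k$. Under $\mathbb P_0$, let $x\sim\mathcal N(0,\Sigma)$ independently of the training data given $\Sigma$. For a large fixed $L$, the event
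$$\mathcal D=\{\|S_k\|\le L,\ \|\bar x\|\le L,\ \|x\|^2\le Lp\}$$
has probability tending to one. Define $\tilde S_l=\Sigma^{-1/2}S_l\Sigma^{-1/2}$, $S_0=S+xx^\top/\nu$, and
$$\Theta_k=\rho_k(\Sigma)+\sum_lc_l\,C_{kl}\circ\tilde S_l,\qquad (v_k)_k=V(\Sigma)B(\Sigma)^{-1}\bar x.$$

**Lemma 2.** The prior has the following properties.

(a) The parameter has profile $\Pi$ in probability.

(b) The laws $\mathbb P_0,\dots,\mathbb P_K$ are mutually contiguous. Up to a deterministic sequence and $o_P(1)$, $\log(d\mathbb P_k/d\mathbb P_0)$ equals
$$\ell_k=\frac1{2\sqrt p}x^\top\Sigma^{-1/2}\Theta_k\Sigma^{-1/2}x+x^\top v_k.\tag{6}$$

(c) On $\mathcal D$, up to a uniform factor $1+o(1)$, the $\mathbb P_0$-posterior density of $O$ is proportional to $e^\Psi$, where
$$\Psi=-\frac\nu2\operatorname{tr}(S_0\Sigma^{-1})+\Psi_1-\frac p2\bar x^\top B_p(\Sigma)^{-1}\bar x.\tag{7}$$
Here $\Psi_1/\sqrt p$ is a combination, with bounded coefficients, of finitely many traces $\operatorname{tr}(f(\Sigma)S_k)$ and $\operatorname{tr}(f(\Sigma)S_kg(\Sigma)S_l)$.

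*Proof.* *Part (c).* The determinants in the prior cancel those in the likelihood. The remaining dependence on $E$ is $\exp\sum_k\operatorname{tr}(E_kT_k)$, with $T_k=\nu_k(\tilde S_k-I)/2$. Given $\Sigma$ and the training data, $E$ therefore has the law of $\bar E+E^\circ$ conditioned on $\max_k\|E_k\|\le\varepsilon$. Here $E^\circ$ has the centered version of $\mathfrak g$, and
$$\bar E_k=p^{-1/2}\Big(r_k(\Sigma)+\sum_l\frac{\nu_l}p\,C_{kl}\circ(\tilde S_l-I)\Big).$$
On $\mathcal D$ we have $\|\bar E_k\|=O(p^{-1/2})$ uniformly in $O$. Also $\|E_k^\circ\|=O(p^{-1/4})$ with probability tending to one. The conditioning event thus has probability $1-o(1)$ uniformly. Integrating out $E$ gives (7), up to a constant, with
$$\Psi_1=p^{-1/2}\sum_k\operatorname{tr}(r_k(\Sigma)T_k)+p^{-3/2}\sum_{k,l}\operatorname{tr}\big(T_k(C_{kl}\circ T_l)\big).$$

*Part (a).* We have $\|\bar E_k\|_F=O(1)$, and $\tau(g(\Sigma)(\tilde S_l-I))\to0$ for continuous $g$. The law of large numbers for $E^\circ$ shows that $E$ satisfies the last two limits in (1) with $r$ in place of $\rho$. Expanding $\Delta_k=E_k+E_k^2+\cdots$ changes $r$ into $\rho$ and leaves $C$ unchanged. The means have covariance $(\Sigma V(\Sigma)+o(1))/p$, which gives the first limit.

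*Part (b).* Given $\Sigma,E$ and the training data, $\mu_k$ is normal with mean $\Sigma v_k+o(1)$ and covariance of norm $O(1/p)$. At a cost $o(1)$ in total variation, we may therefore take $x\sim\mathcal N(\Sigma v_k,\Sigma_k)$. Put $z=\Sigma^{-1/2}(x-\Sigma v_k)$. Its density relative to $\mathcal N(0,I)$ is the posterior mean of
$$\det(I-E_k)^{1/2}e^{z^\top E_kz/2}.$$

The function $\log\det(I-E_k)$ is $2\sqrt p$-Lipschitz on $\{\|E_k\|\le1/2\}$. By Gaussian concentration it is within $O_P(p^{-1/4})$ of a number $d$ that depends only on $\Sigma$ and the training data. Restrict $E$ further by
$$\|E_k\|_F\le p^{1/3},\qquad|\log\det(I-E_k)-d|\le p^{-1/8}.$$
This discards probability $o(1)$.

For $\|z\|^2\le2p$, tilting by $e^{z^\top E_kz/2}$ shifts each Gaussian matrix by a matrix whose trace and Frobenius norm are $O(p^{-1/2})$. This changes the log determinant by $O(p^{-1/6})$. All the restrictions therefore still hold with probability $1-o(1)$ after tilting. Up to a factor $1+o(1)$, the retained density is proportional to
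$$\exp\Big(\tfrac12z^\top\bar E_kz+\tfrac14p^{-3/2}\sum_jC^{(j)}_{kk}\,(z^\top f_j(\Sigma)z)(z^\top g_j(\Sigma)z)\Big).$$

Consider the set where $\|z\|^2\le2p$ and each of the forms $z^\top f_j(\Sigma)z$, $z^\top g_j(\Sigma)z$ is within $p^{5/8}$ of the corresponding trace. On this set, linearize the products and use $\sum_lc_lC_{kl}=0$. The exponent becomes
$$\tfrac12p^{-1/2}z^\top(\Theta_k+o(1))z+\text{const}+o(1),$$
where the inner $o(1)$ is a matrix independent of $z$ with vanishing norm. The set has probability tending to one both under the mixture, by (a), and under the normal law with this exponent. Hence the law of $z$ is within $o(1)$ in total variation of $\mathcal N(0,(I-\Theta_k/\sqrt p)^{-1})$.

Since $\|\Theta_k\|$ and $\|v_k\|$ are bounded, contiguity and (6) follow from the Gaussian likelihood ratio. Its constant term is
$$-\frac{\operatorname{tr}\Theta_k}{2\sqrt p}-\frac{\tau(\Theta_k^2)}4-\frac{v_k^\top\Sigma v_k}2+o_P(1),$$
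which is deterministic up to $o_P(1)$ by Lemma 1. ∎

## Appendix C. Proofs of Theorem 1(i) and Proposition 1

**Lemma 3.** In (5), each $m_k-m_l$ lies in the range of $\Gamma$. The Bayes error $R_D$ of the laws $\mathcal N(m_k,\Gamma)$ decreases to $R(G)$ as $D\to\infty$. The same holds for the uncentered features.

*Proof.* First take a smooth profile and the uncentered features, and work under $\mathbb P_0$. The features and the $\ell_k$ are jointly asymptotically normal after centering. By Le Cam's third lemma, the shift of the features under class $k$ is their limiting covariance with $\ell_k$. Thus $R_D=R(G_D)$, where $G_D$ is the covariance matrix of the projections of the $\ell_k$ on the span of the features.

To compute limiting covariances we may put $\Delta_k=0$ in the $S_k$. Then $S=YY^\top/\nu$, where the $\nu$ columns of $Y$ are independent $\mathcal N(0,\Sigma)$ vectors. For matrices $A,A'$ of the form $q(S)$ or $f(\Sigma)\Sigma^{-1}$, put $\langle A,A'\rangle=\lim\tau(A\Sigma A'S)$. Then
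$$\langle q,q'\rangle=\int\lambda\delta qq'\,dF,\qquad\langle q,f(\Sigma)\Sigma^{-1}\rangle=\int\lambda q\hat f\,dF.\tag{8}$$
The projection of $f(\Sigma)\Sigma^{-1}$ on the closure of the polynomials is therefore $\hat f/\delta$. Two such projections have inner product $\int\omega\hat f\hat g\,dF$.

*Shape term.* For a vector $\alpha$ with $\sum_lc_l\alpha_l=0$, put $M_\alpha=\sum_lc_l\alpha_lS_l$. Asymptotically $M_\alpha=YJY^\top/p$, where $J$ is diagonal, equals $\alpha_l$ on class $l$, and has vanishing normalized trace. The law of $Y$ is right orthogonally invariant. Write $\tau_\nu$ for the normalized trace on $\nu\times\nu$ matrices. For matrices $X_i=Y^\top(\cdot)Y/p$, asymptotic freeness [15] gives
$$\tau_\nu(JX_1)\to0,\qquad\tau_\nu(JX_1J'X_2)-\tau_\nu(JJ')\tau_\nu(X_1)\tau_\nu(X_2)\to0.$$
Consequently $p^{-1/2}x^\top A_1M_\alpha A_2x$ and $p^{-1/2}x^\top A_1'M_{\alpha'}A_2'x$ have limiting covariance
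$$\alpha^\top N\alpha'\big(\langle A_1,A_1'\rangle\langle A_2,A_2'\rangle+\langle A_1,A_2'\rangle\langle A_2,A_1'\rangle\big).$$
These statistics are asymptotically uncorrelated with the remaining parts of (4) and (6), which are the radial forms and the linear forms. The covariance above is that of a symmetric tensor product, so projection acts on each factor separately. By (8), the projected shape parts of (6) have as covariance the last term of (2).

*Radial term.* The vectors $S_0^ax$, $a\le D$, are obtained from the vectors $S^ax$ by a unitriangular transformation whose coefficients converge in probability. Either family may therefore be used to compute projections. Since $x$ is exchangeable with the columns of $Y$,
$$p^{-1}x^\top q(S_0)f(\Sigma)q'(S_0)x\to\int\lambda qq'\hat f\,dF.\tag{9}$$
The limiting covariance of $p^{-1/2}x^\top q(S)x$ with another such feature is $2\lim p^{-1}(q(S)x)^\top\Sigma(q'(S)x)$. Its limiting covariance with the radial part of $\ell_k$ is $\lim p^{-1}x^\top\rho_k(\Sigma)q(S)x$. After the change of basis these become $2\int\lambda\delta qq'dF$ and $\int\lambda\hat\rho_kq\,dF$. Projection gives the second term of (2).

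*Mean term.* The features $x^\top q(S)\bar x_j$ and $x^\top q'(S)\bar x_l$ have limiting covariance $\lim p^{-1}(q(S)x)^\top B_{jl}(\Sigma)(q'(S)x)$. The limiting covariance of $x^\top q(S)\bar x_l$ with $x^\top v_k$ is $\lim p^{-1}x^\top V_{kl}(\Sigma)q(S)x$. By (9), after the same change of basis these become $\int\lambda qq'\hat B_{jl}\,dF$ and $\int\lambda q\hat V_{kl}\,dF$. The projection has coefficient matrix $\hat V\hat B^{-1}$, and its covariance is the first term of (2).

Since $\hat B\pi=(\delta/c)\mathbf 1$ and $\hat V\pi=0$, we have $\hat V\hat B^{-1}\mathbf 1=0$. So only contrasts of the sample means are needed, and the centered features give the same limit.

The formulas just obtained for the covariances and shifts are continuous in the profile, as are the limits in (5). They therefore hold for every profile. The shifts are inner products with elements of the completed feature space, which gives the range condition. The same projections give $G_D\to G$. Monotonicity of $R_D$ holds because the feature sets are nested. ∎

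*Proof of Theorem 1(i).* Fix $D$ and $t$. By (5) and the moment bounds, $\bar\psi_k-\psi_p^0\to m_k$ and $\hat\Gamma\to\Gamma$ in probability. The error of the rule in step 2 therefore converges to that of the corresponding ridge rule for the laws $\mathcal N(m_k,\Gamma)$. Ties between classes with different $m_k$ have limiting probability zero, by the range condition. Classes with equal $m_k$ have the same limiting law, so ties between them do not affect the average error.

As $t\to0$, the error of the ridge rule tends to $R_D$. By Hoeffding's inequality, step 3 selects a rule whose error is within $o_P(1)$ of the smallest among the $O(\log^2p)$ candidates. Lemma 3 completes the proof. ∎

*Proof of Proposition 1.* The transform fixes constants, and $\hat B=\delta(V+N^{-1})$. This gives the formula for $G$. By (8), $e$ is the squared norm of a projection of $\Sigma^{-1}$, which has norm one, so $e\le1$. Also $e=\sup_qe(q)$ in (3), with equality exactly when $q\propto1/\delta$ on $(0,\infty)$. The two lower bounds follow from $\tau(S\Sigma)\to\int s^2dH$ and, for $c>1$, $\tau(\Sigma S^{-1})\to(1-1/c)^{-1}$. ∎

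## Appendix D. The posterior of the common covariance matrix

Keep the prior of Appendix B. "The data" now includes $x$.

Let $W$ be a fixed symmetric linear combination of matrices $f(\Sigma)$ and $f(\Sigma)S_lg(\Sigma)$. Let $v$ be a fixed linear combination of vectors $f(\Sigma)\bar x_l$. Let $W_D$ be the projection of $W$ on the span of $I$ and the symmetrized $S^aS_lS^b$, $a,b\le D$. Let $v_D$ be the projection of $v$ on the span of the $S^a\bar x_l$, $a\le D$. We use the limiting inner products $\lim\tau(XX')$ and $\lim u^\top u'$ from Lemma 1, so the coefficients are deterministic.

**Lemma 4.** For every $\epsilon>0$, the following holds for all sufficiently large $D$. If $\|Z\|_F\le\sqrt p$ and $\|w\|\le1$, and $(Z,w)$ is conditionally independent of $\Sigma$ given the data, then
$$\limsup\ \mathbb E_1\min\big\{1,\ |\tau(Z(W-W_D))|+|w^\top(v-v_D)|\big\}\le\epsilon.$$

*Proof.* The pair $(Z,w)$ is generated from the data by a Markov kernel. By contiguity, it suffices to prove the claim under $\mathbb P_0$ for every such kernel. We work on $\mathcal D$ and treat $e^\Psi$ as the posterior density. The uniform factor in Lemma 2(c) does not affect the bounds below.

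*Step 1: choice of blocks.* Fix $\alpha\in(0,1)$ and an integer $J$. Cut the line into intervals of length $\eta\le1$ whose endpoints are not atoms of $F$. Let $P_b$ be the corresponding spectral projectors of $S_0$. Call $b$ *large* if its interval has $F$-mass at least $\alpha\eta$.

For large $b$, let $Q_b$ project onto the orthogonal complement of $P_b\bar x_1,\dots,P_b\bar x_K$ within the range of $P_b$. Let $p_b$ be its rank, and put $Q=\sum_bQ_b$. With probability tending to one,
$$p_*:=\min_bp_b\ge\alpha\eta p/2,\qquad\operatorname{rank}(I-Q)\le L\alpha p.$$
The group $\mathcal H=\prod_b\mathrm{SO}(p_b)$ acts on the ranges of the $Q_b$, and on the parameter by $O\mapsto hO$. It fixes each $\bar x_l$, so the last term of (7) is invariant.

The gradient of the other two terms with respect to left rotations is an antisymmetric matrix
$$\Xi=\pm\tfrac\nu2(S_0\Sigma^{-1}-\Sigma^{-1}S_0)+\Xi_1,\qquad\|\Xi_1\|\le L\sqrt p.$$
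In the eigenbasis of $S_0$, the commutator has entries $(\lambda_i-\lambda_j)(\Sigma^{-1})_{ij}$. For every real $t$,
$$\sum_{m\ge1}4^mt^2\,1\{|t|\le2^{-m}\}\le4/3.$$
Summing over the entries shows that, for some $\eta\in\{2^{-1},\dots,2^{-J}\}$, the matrix $\Xi_\eta=\sum_bP_b\Xi P_b$ satisfies
$$p_*^{-2}\,\mathbb E\|\Xi_\eta\|_F^2\le Lp/(J\alpha^2)+o(p).\tag{10}$$
Use this $\eta$. It may depend on $p$, but takes only finitely many values. Put $\beta=\sqrt\alpha+1/(\alpha\sqrt J)$. In Steps 2 and 3, allow $Z,w$ to depend also on the orbit $\mathcal HO$.

*Step 2: matrices.* We use the following facts [16], [17]. On a compact manifold with Ricci curvature at least $\kappa>0$, the uniform probability measure has Poincaré constant at most $1/\kappa$. Moreover, the squared quadratic Wasserstein distance from a smooth density $g$ to that measure is at most $\kappa^{-2}\int\|\nabla\log g\|^2g$. For $\mathcal H$ with the Frobenius metric, $\kappa\ge(p_*-2)/4$.

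Apply the transport bound on each orbit. By (10), there is a coupling with $\tilde O$ uniform on that orbit and
$$\mathbb E\|O-\tilde O\|_F^2\le Lp/(J\alpha^2)+o(p).$$
The matrix $W$ is Lipschitz in $O$ for the Frobenius norm. Compressing each of its factors by $Q$ changes it by at most $L\sqrt{\alpha p}$. Let $\bar W$ be the orbit average of the compressed matrix. The Poincaré inequality at $\tilde O$ now gives
$$\mathbb E|\tau(Z(W-\bar W))|\le L\beta+o(1).\tag{11}$$

To describe $\bar W$, consider one term, with compressed outer factors $A,A'$. The map
$$M\mapsto\int_{\mathcal H}\operatorname{sym}(hAh^\top M\,hA'h^\top)\,dh$$
on symmetric matrices commutes with conjugation by $\mathcal H$ and has bounded norm. Apart from the block-scalar matrices, this representation splits into pairwise inequivalent, absolutely irreducible parts. These are the traceless diagonal blocks and the pairs of off-diagonal blocks.

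By Schur's lemma, $\bar W$ is a combination of the $Q_b$ and the symmetrized $Q_bS_lQ_{b'}$. Its coefficients are bounded and constant on the orbit. Replace $Q_b$ by $P_b$, a change of bounded rank. Then approximate each $P_b$ in normalized Frobenius norm by a polynomial in $S$ that is bounded by $2$ on the spectrum. For large $D$, (11) thus remains true with $\bar W$ replaced by a matrix $\tilde W$ in the degree-$D$ span. Its coefficients are again bounded and constant on the orbit.

*Step 3: vectors.* Consider one term $u=f(\Sigma)\bar x_l$. Under the group action it becomes $hu$. For large $b$ write
$$P_bu=Q_bu+\sum_ja_{bj}P_b\bar x_j.$$
The coefficients $a_{bj}$ are constant on the orbit.

Given $\Sigma$, the vector $\bar x$ is independent of the $P_b$ and of $\Xi$. Its covariance lies between $I/(Lp)$ and $LI/p$. Three consequences follow.

- The part of $u$ in the blocks that are not large has expected squared norm at most $L\alpha+o(1)$.
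- With probability tending to one, $|a_{bj}|\le L$. Indeed, the Gram matrix of the $P_b\bar x_j$ is bounded below, and $\|P_bu\|^2$ is bounded above, by constant multiples of $\tau(P_b)$.
- By the decomposition of $P_bu$ and (10),
$$p_*^{-2}\,\mathbb E\Big\|\sum_bQ_b\Xi Q_bu\Big\|^2\le L/(J\alpha^2)+o(1).\tag{12}$$

In (12), the event where the coefficient bound fails contributes $o(1)$, because the integrand is bounded for fixed $\alpha,J$.

Put $t=w^\top Qu$ and $g=\sum_b2w^\top Q_bu/(p_b-1)$. The Laplacian of $g$ on $\mathcal H$ is $-t$. Integration by parts on the orbit gives
$$\mathbb Et^2=\mathbb E[\nabla t\cdot\nabla g]+\mathbb E[t\,\nabla g\cdot\nabla\Psi].$$
The first term is $O(1/p_*)$. Cauchy–Schwarz and (12) bound the second, and give $\mathbb Et^2\le L/(J\alpha^2)+o(1)$.

Approximate the $P_b\bar x_j$ by polynomials in $S$ applied to $\bar x_j$, again using independence. We obtain a vector $\tilde v$ in the degree-$D$ span, with bounded coefficients constant on the orbit, such that
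$$\mathbb E|w^\top(v-\tilde v)|\le L\beta+o(1).$$

*Step 4: deterministic coefficients.* The matrix $X=\tilde W-W_D$ belongs to the degree-$D$ span and has bounded coefficients. By the definition of $W_D$, $\tau(X(W-W_D))=o_P(1)$. Therefore
$$\tau(X^2)=\tau(X(\tilde W-W))+o_P(1).$$
We may take $Z=\sqrt p\,X/\|X\|_F$ in Step 2. It follows that $\|X\|_F/\sqrt p$ is at most a variable of mean $L\beta+o(1)$, plus $o_P(1)$. The same argument applies to $\tilde v-v_D$. Choosing first $\alpha$ small and then $J$ large proves the lemma. ∎

## Appendix E. Proof of Theorem 1(ii)

We first bound the Bayes error for a smooth profile. Work under $\mathbb P_1$. Write $X\simeq X'$ when $X-X'$ is a deterministic sequence plus $o_P(1)$. By sufficiency, we may assume that the classifier depends only on $x$, the $S_k$ and the $\bar x_k$.

*Step 1: the new observation as a random direction.* Add $x$ to class 1, and put
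$$y=\sqrt{\frac{n_1}{n_1+1}}\,(x-\bar x_1),\qquad S_1^+=S_1+\frac{yy^\top}{\nu_1},\qquad\bar x_1^+=\frac{n_1\bar x_1+x}{n_1+1}.$$
A superscript $+$ denotes substitution of these statistics for $S_1$ and $\bar x_1$. Let $\mathcal S$ consist of all the $S_k^+$ and $\bar x_k^+$.

Choose a $p\times n_1$ matrix $Y$, measurably in $\mathcal S$, with $YY^\top=\nu_1S_1^+$. By rotation invariance of the within-class contrasts, we may represent $y=Yu$, where $u$ is uniform on the unit sphere and independent of $(\theta,\mathcal S)$. The classifier is then a function of $(\mathcal S,u)$, while the posterior of $\Sigma$ depends only on $\mathcal S$.

We need to pass between statistics with and without $+$. Substituting $x=\bar x_1^++\sqrt{n_1/(n_1+1)}\,y$ shows that replacing $(x,\bar x)$ by $(y,\bar x^+)$ preserves (6) and the uncentered features up to $\simeq$.

Expanding the rank-one update of $S_1$ produces polynomials in forms $p^{-1}y^\top Ay$, where $A$ is a subproduct of the original matrix product. By Lemma 1, each such form is a convergent deterministic sequence plus $O_P(p^{-1/2})$. Linearizing these polynomials has two consequences. First,
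$$\ell_k-\ell_1\simeq p^{-1/2}y^\top W^+y+y^\top v^+$$
for some $W,v$ of the form in Appendix D, depending on $k$. Second, $p^{-1/2}y^\top W_D^+y+y^\top v_D^+$ is $\simeq$ to a fixed linear combination of the uncentered features of degree $D$.

Put
$$X=p^{-1/2}Y^\top(W^+-W_D^+)Y,\qquad\zeta=Y^\top(v^+-v_D^+),$$
and let $X^\circ$ be the traceless part of $X$. By Lemma 1, $\operatorname{tr}X/n_1\simeq0$. Lemma 2(b) therefore gives
$$\log\frac{d\mathbb P_k}{d\mathbb P_1}=A_k+U_k+o_P(1),\qquad U_k=u^\top X^\circ u+\zeta^\top u,\tag{13}$$
where $A_k$ is a fixed linear combination of the features plus a deterministic sequence.

*Step 2: the residual is nearly independent of the data.* Draw $\Sigma'$ independently from the posterior given $\mathcal S$, and use it to define $X',\zeta',U_k'$. Since $\|X\|/n_1=O_P(p^{-1/2})$, the pair $(U_k,U_k')$ is asymptotically centered normal given $(\mathcal S,\Sigma,\Sigma')$.

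By Lemma 1, both variances tend to a constant $s_k^2$. This constant is bounded uniformly in $D$, because $W_D,v_D$ are projections. The covariance is
$$\varrho=2n_1^{-2}\operatorname{tr}(X^\circ X'^\circ)+n_1^{-1}\zeta^\top\zeta'.$$
Apply Lemma 4 with constant multiples of $Z=p^{-3/2}YX'^\circ Y^\top$ and $w=Y\zeta'/p$. With probability tending to one, these obey the required norm bounds with constants independent of $D$. Removing the superscripts $+$ changes the residual matrix by $o_P(\sqrt p)$ in Frobenius norm and the residual vector by $o_P(1)$. Thus, for large $D$,
$$\limsup\mathbb E_1\min(1,|\varrho|)\le L\epsilon.$$

Let $\chi(t)=\min(e^t,e^T)$, and let $a_k$ be the mean of $\chi$ under $\mathcal N(0,s_k^2)$. For a centered normal pair with these variances, Gaussian interpolation bounds the covariance of the two values of $\chi$ by $e^{2T}|\varrho|$. Since
$$\mathbb E_1\big(\mathbb E_1[\chi(U_k)\mid\mathcal S,u]\big)^2=\mathbb E_1[\chi(U_k)\chi(U_k')],$$
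we obtain
$$\limsup\ \mathbb E_1\big(\mathbb E_1[\chi(U_k)\mid\mathcal S,u]-a_k\big)^2\le Le^{2T}\epsilon.\tag{14}$$

*Step 3: comparison of classifiers.* The variables $A_k,U_k$ are asymptotically tight under $\mathbb P_1$, uniformly in $D$. By contiguity, the same is true under $\mathbb P_k$. Let $\varphi_k$ be the probability that a classifier selects class $k$. Equations (13) and (14) give, uniformly over classifiers,
$$\Big|\sum_k\mathbb E_k\varphi_k-\mathbb E_1\sum_k\varphi_k\,a_k\chi(A_k)\Big|\le\iota(T)+Le^{2T}\sqrt\epsilon+o(1),\tag{15}$$
where $\iota(T)\to0$ as $T\to\infty$, independently of $D$.

The second sum is maximized pointwise, to within $\epsilon$, by a softmax of the numbers $a_k\chi(A_k)$. This rule is a continuous function of $A_1,\dots,A_K$. Along any subsequence on which the centered intercepts of the $A_k$ converge, (5) shows that its limiting error is at least $R_D$. By Lemma 3, $R_D\ge R(G)$.

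Apply (15) both to this rule and to the given classifier. Taking $T$ large and then $\epsilon$ small proves that the Bayes error is at least $R(G)-o(1)$.

*Step 4: deterministic parameters.* For a general profile, use smooth approximations whose index increases sufficiently slowly with $p$. Continuity of $R(G)$ preserves the lower bound.

By Lemma 2(a), the prior gives probability tending to one to parameters satisfying (1), with vanishing tolerance, for a growing list of functions from a countable dense set. The measures represented by the left sides of (1) have uniformly bounded total variation with probability tending to one. For the second line, this follows in the eigenbasis of $\Sigma$ from
$$p^{-1/2}\sum_i|(\Delta_k)_{ii}|\le\|\operatorname{diag}E_k\|_F+2p^{-1/2}\|E_k\|_F^2.$$
For the other two lines it follows from Cauchy–Schwarz. Choose $\theta_p$ among these parameters with error at least $R(G)-o(1)$. This sequence has profile $\Pi$. ∎

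## Appendix F. Proof of Theorem 2

*Upper bound.* The spatial signs have the same law as the signs of Gaussian vectors $g_i\sim\mathcal N(0,\Sigma_k)$. Uniformly over the training sample,
$$p/\|g_i\|^2=1/\tau(\Sigma)+O_P\big(\sqrt{\log p/p}\big).$$
The sign-based $S_k$ thus differs from the Gaussian SCM divided by $\tau(\Sigma)$ by $O_P(\sqrt{\log p})$ in Frobenius norm.

For a feature matrix $W$, put $W^\circ=W-I\,\tau(W\Sigma)/\tau(\Sigma)$. At a new observation with underlying Gaussian vector $g$, the feature equals a class-independent shift plus
$$\sqrt p\,\frac{g^\top W^\circ g}{\|g\|^2}=\frac{g^\top W^\circ g}{\sqrt p\,\tau(\Sigma)}+o_P(1).$$
Replacing $W^\circ$ by its Gaussian counterpart changes the conditional mean of this form by
$$O_P\big(p^{-1/2}\sqrt{\log p}\,\|\Delta_k\|_F\big)=o_P(1),$$
because both matrices satisfy $\operatorname{tr}(W^\circ\Sigma)=0$. The remaining change has vanishing conditional variance.

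Hence (5) holds with exactly those quadratic features that are asymptotically uncorrelated with the scale statistic $p^{-1/2}g^\top\Sigma^{-1}g$. In the proof of Lemma 3, this statistic corresponds to a constant radial profile. Removing its projection replaces $\rho$ by $\rho-\rho^*$ and leaves the shape term unchanged. The proof of Theorem 1(i) now gives the bound $R(G_{\rm ell})$.

*Lower bound.* Consider the Gaussian profile $(H,0,\rho-\rho^*,C)$ with $\mu=0$ and sample sizes $n_k+1$. The orthonormal within-class contrasts provide $n_k$ independent centered observations, to which any given classifier can be applied. Since $V=0$, we have $\|\mu_k\|\to0$. The law of the new observation is therefore within $o(1)$ in total variation of its centered version.

Theorem 1(ii) yields centered Gaussian populations $\mathcal N(0,\Sigma_k')$ on which the classifier has error at least $R(G_{\rm ell})-o(1)$. These are elliptical populations with scatter matrices $(1+\rho_k^*/\sqrt p)\Sigma_k'$, which have the original profile. ∎
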